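\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bP{{\mathbb P}} \def\bE{{\mathbb E}} \def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}} \def\bZ{{\mathbb Z}}
\def\sA{{\cal A}} \def\sB{{\cal B}} \def\sC{{\cal C}} \def\sE{{\cal E}}
\def\sF{{\cal F}} \def\sG{{\cal G}} \def\sI{{\cal I}} \def\sL{{\cal L}}
\def\sM{{\cal M}} \def\sR{{\cal R}} \def\sT{{\cal T}} \def\sW{{\cal W}}
\def\Ci{\sC_\infty} \def\eps{\varepsilon} \def\om{\omega} \def\Lam{\Lambda}
\def\lra{\leftrightarrow} \def\nlra{\nleftrightarrow}
\def\br#1{\langle #1\rangle}
\def\Cap{\mathop{\rm cap}\nolimits} \def\hgt{\mathop{\rm ht}\nolimits}
\def\vol{{\sf v}} \def\en{{\bf e}}
\def\proof{\medskip\noindent{\sl Proof. }}
\def\proofof#1{\medskip\noindent{\sl Proof of #1. }}
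\def\qed{\hfill$\square$\bigskip}

\begin{document}

\title{\bf The Onset of the Local Limit Theorem on Slightly Supercritical Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random walk on the infinite percolation cluster in $\bZ^d$, $d\ge 11$, at $p=p_c+\eps$, when $\eps\to0$ and $t\to\infty$ together. The central limit theorem holds as soon as $t\gg\eps^{-3}$. The local limit theorem, in total variation, holds for $t\gg\eps^{-3}\log(1/\eps)$, and fails completely between these two times. The main step is a Poincar\'e inequality at the correlation length, with a constant of order $\eps^{-3}$.
\end{abstract}

\section{Introduction}

Consider bond percolation on the nearest-neighbour lattice $\bZ^d$ with parameter $p=p_c+\eps>p_c$; see \cite{Gr} for the basic theory. Put $\om_{xy}=1$ if $\{x,y\}$ is an open edge, and $\om_{xy}=0$ otherwise. Let $\sC(x)$ be the cluster of $x$, $\Ci$ the infinite cluster, and $\bP_0=\bP(\,\cdot\mid 0\in\Ci)$. Take either $\mu_x=\sum_y\om_{xy}$ (the myopic ant) or $\mu_x=2d$ (the blind ant), and let $(Y_t,P^x_\om)$ be the continuous time walk on $\Ci$ with generator
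$$ \sL f(x)=\mu_x^{-1}\sum_y\om_{xy}(f(y)-f(x)). $$
Its heat kernel is $q_t(x,y)=P^x_\om(Y_t=y)/\mu_y$.

For fixed $p$ this walk is well understood. Barlow \cite{B} proved Gaussian bounds for $q_t$, and a quenched invariance principle, with covariance $D(p)I$, was proved in \cite{SS,BB,MP}. Barlow and Hambly \cite{BH} deduced a local limit theorem: $t^{d/2}|q_t(0,x)-a^{-1}k_t(x)|\to0$ uniformly in $x\in\Ci$, where
$$ a=\bE(\mu_0;0\in\Ci),\qquad k_t(x)=(2\pi Dt)^{-d/2}e^{-|x|^2/2Dt}. $$
Dario and Gu \cite{DaG} gave rates of convergence. None of these results says how long one must wait for Gaussian behaviour when $p$ is close to $p_c$.

It was this regime that de Gennes \cite{DG} had in mind for his ant in the labyrinth. We study it in high dimensions. Throughout we assume that $d>6$ and that
\begin{equation}\label{T}
 \bP_{p_c}(x\lra y)\asymp (1\vee|x-y|)^{2-d}.
\end{equation}
This is a theorem for $d\ge11$: see \cite{H,FH}. The walk at $p_c$ is then subdiffusive \cite{KN1}, and on large critical clusters its scaling limit has been identified \cite{CCF}. Scaling theory \cite{GAA} predicts that for $p>p_c$ the critical behaviour gives way to ordinary diffusion at distance $\eps^{-1/2}$ and time $\eps^{-3}$, so that $D(p)\asymp\eps^2$. The mean-field exponent of the diffusivity was recently established in high dimensions by Gu, Hutchcroft and Li \cite{GHL}. That exponent concerns the limit $t\to\infty$, taken before $p\downarrow p_c$.

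Our main result lets the two limits be taken together. It confirms the predicted time for the central limit theorem. For the local limit theorem the prediction is wrong: there is a second, longer, time scale. Set
$$ \Delta_t=\sum_{x\in\Ci}\big|q_t(0,x)-a^{-1}k_t(x)\big|\,\mu_x. $$

\begin{theorem}\label{main}
Let $d\ge11$, or more generally let $d>6$ and assume \eqref{T}. Let $p\downarrow p_c$, and let $t=t(p)$ satisfy $\eps^3t\to\infty$. Then the following limits hold in $\bP_0$-probability.

\noindent(a) For each $\xi\in\bR^d$,
$$ E^0_\om\exp\big(i\xi\cdot Y_t/\sqrt{D(p)t}\,\big)\to e^{-|\xi|^2/2}. $$
(b) If $\eps^3t/\log(1/\eps)\to\infty$, then $\Delta_t\to0$.

\noindent(c) If $\eps^3t/\log(1/\eps)\to0$, then $\Delta_t\to2$.
\end{theorem}

Thus for $\eps^{-3}\ll t\ll\eps^{-3}\log(1/\eps)$ the law of $Y_t$ is Gaussian when seen from afar, yet is asymptotically singular with respect to the Gaussian measure on $\Ci$. The reason is that a box of side $\eps^{-1/2}$ contains about $\eps^{1-d/2}$ points of $\Ci$, while in time $\eps^{-3}$ the walk explores only about $\eps^{-2}$ of them. The box behaves like a sparse expander with $\eps^{-(d-6)/2}$ nodes, on which each step takes time $\eps^{-3}$, and a logarithmic number of steps is needed to mix. Compare the mixing results for the Erd\H{o}s--R\'enyi giant component in \cite{DLP,BLPS}.

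The following theorem makes the expansion precise. Write $\|x\|$ for the maximum norm, $\Lam_n(x)=\{y:\|y-x\|\le n\}$ and $\Lam_n=\Lam_n(0)$. Let $f_S$ be the mean of $f$ on $S$, and $\sE_S(f)$ the sum of $|f(x)-f(y)|^2$ over the open edges $\{x,y\}$ in $S$.

\begin{theorem}\label{poinc}
For each $L\ge1$ and $\eta>0$ there exists $C$ such that, if $\eps$ is small, the following holds with probability at least $1-\eta$. There is a set $\sG\subset\Ci\cap\Lam_{L/\sqrt\eps}$, containing all but $\eta\eps^{1-d/2}$ points of $\Ci\cap\Lam_{L/\sqrt\eps}$, such that for every $f$
$$ \sum_{x\in\sG}|f(x)-f_\sG|^2\le C\eps^{-3}\,\sE_{\Lam_{C/\sqrt\eps}}(f). $$
\end{theorem}

\noindent{\bf Remarks.} 1. We do not use \cite{GHL}. The estimate $D(p)\asymp\eps^2$, which is due to them, is recovered in the proof of (a).

\noindent2. The local limit theorem in \cite{BH} is in the supremum norm, and ours is in $L^1(\mu)$. We do not find the time at which the supremum norm version starts to hold; we expect traps to delay it further. Nor do we describe what happens when $t\asymp\eps^{-3}\log(1/\eps)$.

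\medskip
Section 2 collects estimates for balls in the graph metric. In Section 3 we prove a Poincar\'e inequality in one box, and in Section 4 we join the boxes together, proving Theorem \ref{poinc} and a Green's function estimate. Section 5 proves the central limit theorem, and Section 6 proves parts (b) and (c) of Theorem \ref{main}. Earlier ideas are credited where they are used.

Constants $c,C$ may vary from line to line, and may depend on parameters that have already been fixed, but never on $p$. Every statement is for $\eps$ below a threshold which may depend on all the parameters in it.

\section{Intrinsic balls near criticality}

Write $\br x=\|x\|\vee1$, $\tau^S(x,y)=\bP_{p_c}(x\lra y\hbox{ in }S)$ and $\tau=\tau^{\bZ^d}$. For $H\subset\bZ^d$ let $d_H$ be the distance in the open subgraph on $H$, let $B_H(x,r)=\{y:d_H(x,y)\le r\}$, and let $\hgt_H(x)$ be the supremum of the finite values of $d_H(x,\cdot)$. When $H=\bZ^d$ we write $d_\om$, $B$ and $\hgt$. An {\sl $n$-arm} from $x$ is an open path from $x$ to some $y$ with $\|x-y\|\ge n$.

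We use the BK inequality, Russo's formula, the bound $\bP(0\in\Ci)\ge c\eps$ (see \cite{Gr}), and the following consequences of \eqref{T}:
\begin{gather}
 \bE_{p_c}|B(0,r)|\le Cr,\qquad \bP_{p_c}(\hgt_H(x)\ge r)\le C/r\quad\hbox{for all }H,\label{KN}\\
 \bP_{p'}(0\hbox{ has an $n$-arm})\le Cn^{-2}e^{-cn\sqrt{p_c-p'}},\qquad p_c/2\le p'\le p_c,\label{HMS}\\
 \tau^{\Lam_{2n}}(x,y)\ge cn^{2-d},\qquad x,y\in\Lam_n.\label{CH}
\end{gather}
These are from \cite{KN1}, from \cite{KN2} and \cite[Theorem 1.2]{HMS}, and from \cite[Theorem 2]{CH} respectively. We also use $\sum_w\br{x-w}^{2-d}\br{w-y}^{2-d}\le C\br{x-y}^{4-d}$ and $\sum_x\br x^{6-2d}<\infty$.

Our unit of length is $R=8\lfloor b\eps^{-1/2}\rfloor$, for a small constant $b$. By Russo's formula and BK, $\chi=\max_x\sum_y\bP(x\lra y\hbox{ in }\Lam_R)$ satisfies $d\chi/dp\le2d\chi^2$. As $\chi\le CR^2$ at $p_c$, we can fix $b$ so that at $p$ also
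\begin{equation}\label{chi}
 \sum_y\bP(0\lra y\hbox{ in }\Lam_R)\le CR^2.
\end{equation}
Let $\sA_L$ be the set of vertices which have an $LR$-arm. The next two lemmas hold, with the same $R$, for every percolation parameter in $[p_c,p]$.

\begin{lemma}\label{balls}
Let $M\ge1$ and $r=MR^2$.

\noindent(a) $\bP(d_\om(x,y)\le r)\le C_M\br{x-y}^{2-d}$, \ $\bE|B(x,r)|\le e^{CM}R^2$, \ and $\bE|B(x,r)|^2\le C_MR^6$.

\noindent(b) $\bP(\hgt_H(x)\ge R^2)\le CR^{-2}$ for all $H$, and $\bE(|\sC(x)|\wedge R^4)\le CR^2$.

\noindent(c) The probability that $x$ has an $n$-arm is at most $C(n^{-2}+R^{-2})$. For an $n$-arm of length at most $r$ it is at most $C_Mn^{-2}$, and for one of length at most $s\le R^2$ it is at most $Cn^{-2}e^{-cn/\sqrt s}$.

\noindent(d) The probability that an open self-avoiding path of length $R^2$ starts at $x$ is at most $CR^{-2}$.
\end{lemma}

\proof We can pass from $p$ to $p'<p$ by keeping each open edge with probability $p'/p$. A path of length $r$ then survives with probability $(p'/p)^r$, and a geodesic which survives is still a geodesic. Taking $p'=p_c$ gives the first two bounds in (a), the first in (b), and the second in (c). Taking $p'=p_c(1-1/(2s))$ gives the last bound in (c). The other bounds in (b) and (c) follow by considering whether $\hgt(x)\ge R^2$. If $y,z\in B(x,r)$, then some $w$ is joined to $x,y,z$ by edge-disjoint open paths of length at most $r$. So $\bE|B|^2\le(\bE|B|)^3$ by BK. We call this the tree bound.

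In (d) we may work at $p_c$, with a path $\gamma$ of length $n=4^j\in(R^2/4,R^2]$. Let $\gamma^i$ be its last $n_i=n2^{-i}$ steps, and put $\rho_i=2^j4^{-i}$. By \eqref{HMS}, the event that $\gamma$ has diameter at least $\rho_0$ has probability at most $C/n$. Otherwise there is $i<j/2$ with ${\rm diam}\,\gamma^i<\rho_i$ and ${\rm diam}\,\gamma^{i+1}\ge\rho_{i+1}$. There are then at least $cn_i^3$ triples $y_1,y_2,y_3$, taken in order along $\gamma^i\setminus\gamma^{i+1}$, with mutual distances below $\rho_i$, for which the events
$$ d_\om(x,y_1)\le n,\quad y_1\lra y_2,\quad y_2\lra y_3,\quad y_3\hbox{ has a $(\rho_{i+1}/2)$-arm} $$
occur disjointly. The mean number of such triples is at most $Cn\rho_i^2$. So this case has probability at most $Cn\rho_i^2n_i^{-3}=C2^{-i}/n$, and we sum over $i$. \qed

In particular $a\asymp\bP(0\in\Ci)\asymp R^{-2}$. The next lemma says that balls grow faster than linearly.

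\begin{lemma}\label{growth}
Let $V\ge1$ and $\eta>0$. For all large integers $M$, and all $H$,
$$ \bP\big(\hgt_H(x)\ge MR^2,\ |B_H(x,MR^2)|\le VMR^4\big)\le\eta R^{-2}. $$
The same holds with $x\in\sA_L$ in place of $\hgt_H(x)\ge MR^2$, if $L\ge L(M,\eta)$ and $H\supset\Lam_{LR}(x)$.
\end{lemma}

\proof Let $\Sigma_k=\{y:d_H(x,y)=k\}$, and let $\sF_k$ record $B_H(x,k-1)$ and the edges touching it. Suppose $|\Sigma_k|\le4VR^2$. Reveal the clusters of the points of $\Sigma_k$ in $H\setminus B_H(x,k-1)$ one at a time. By Lemma \ref{balls}(b), each new cluster has height below $R^2$ with conditional probability at least $1-CR^{-2}$. Hence $\bP(\Sigma_{k+R^2}=\emptyset\mid\sF_k)\ge c_V>0$.

Put $k_0=0$, and let $k_{i+1}$ be the first $k\ge k_i+R^2$ with $|\Sigma_k|\le4VR^2$. On the event in the lemma at most $MR^2/4$ of the first $MR^2$ spheres are larger than this, so $k_i+R^2\le MR^2$ for $i\le M/2$. The event therefore has probability at most $CR^{-2}(1-c_V)^{\lfloor M/2\rfloor}$. The last assertion follows from Lemma \ref{balls}(c). \qed

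Let $\Cap(S)$ be the largest mass of a measure $m$ on $S$ with $\sum_vm(v)\tau(v,w)\le1$ for all $w$. If $\sum_{y\in S}\br{v-y}^{2-d}\le K$ for all $v\in S$, then this sum is at most $2^{d-2}K$ for all $v\in\bZ^d$, as one sees by comparing $v$ with a nearest point of $S$. So in this case $\Cap(S)\ge c|S|/K$.

\begin{lemma}\label{reg}
For each $\eta>0$ there are $K,L_1\ge1$ and a stationary random set $\sR$ with the following properties.

\noindent(a) The probability that $x\notin\sR$, while $x\in\sA_{L_1}$ or $|\sC(x)|\ge R^4$, is at most $\eta R^{-2}$.

\noindent(b) $|\sR\cap\Lam_R(w)|\le KR^{d-2}$ for all $w$. If $S\subset\sR$, then $\Cap(S)\ge c|S|/K$ when $|S|\le R^{d-2}$, and $\Cap(S)\ge c|S|/(KL^2)$ when $S\subset\Lam_{4LR}$, $L\ge1$. Here $c=c(d)$.

\noindent(c) If $L\ge L_1$ and $Q$ is a cube of side at least $C(\eta,L)R$, then
$$ \bE\big|\mu(\sA_L\cap Q)-\bE\mu(\sA_L\cap Q)\big|\le 5d\,\eta R^{-2}|Q|. $$
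\end{lemma}

\proof Let $r=MR^2$ and $\sB=\{x:|B(x,r)|\ge R^4\}$. By Lemma \ref{growth} we can choose $M$ and $L_1$ so that (a) holds for $\sB$, with $\eta/2$. If $x,y\in\sB$ and $d_\om(x,y)>2r$, the two events occur disjointly. In the other case we use $1_\sB(x)\le R^{-4}|B(x,r)|$ and the tree bound. This gives
$$ \bP(x,y\in\sB)\le C_MR^{-4}+C_MR^{-2}\br{x-y}^{4-d}. $$
So $\phi(x)=\sum_{y\in\sB\cap\Lam_{2R}(x)}\br{x-y}^{2-d}$ satisfies $\bE(\phi(x);x\in\sB)\le C_MR^{-2}$. Take $\sR=\{x\in\sB:\phi(x)\le2^{2-d}K\}$ with $K$ large. Then (a) holds, and the nearest point comparison gives $\sum_{y\in\sR\cap\Lam_R(w)}\br{w-y}^{2-d}\le K$ for all $w$. This proves the first claim in (b). The points of $S$ outside $\Lam_R(w)$ add at most $1$ to the sum if $|S|\le R^{d-2}$, and at most $CKL^2$ if $S\subset\Lam_{4LR}$. This proves the rest of (b).

For (c), cut $Q$ into boxes with sides in $[R/2,R]$, and truncate the mass of $\sA_L$ in each box at $2dKR^{d-2}$. The total changes by at most $2d|Q\cap\sA_L\setminus\sR|$. The truncated masses are independent at distances greater than $2LR$, and Chebyshev's inequality applies. \qed

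\section{Poincar\'e inequality in a box}

In this section $L$ is an integer, and
$$ \ell=LR,\qquad \Lam=\Lam_{8\ell},\qquad \vol=R^{-2}\ell^d,\qquad \Cap'(S)=\Cap(S\cap\Lam_{4\ell}). $$

\begin{proposition}\label{box}
There exists $c_1=c_1(d)>0$ with the following property. Let $\eta>0$, let $L_1$ be large, and then let $L\ge L_1$ be large. There exists $C$ such that with probability at least $1-\eta$:

\noindent(i) $|\sA_{L_1}\cap[-\ell,\ell)^d|\ge c_1\vol$;

\noindent(ii) there is a set $\sG\subset\sA_{L_1}\cap\Lam_{3\ell}$, containing all but $\eta\vol$ points of $\sA_{L_1}\cap\Lam_{3\ell}$, such that $\sum_{x\in\sG}|f(x)-f_\sG|^2\le CR^6\sE_\Lam(f)$ for all $f$.
\end{proposition}

The proof is by sprinkling. It rests on the next lemma, in which the differential inequality of Duminil-Copin and Tassion \cite{DT} is applied twice.

\begin{lemma}\label{connect}
Let $S_1,S_2,Z\subset\Lam$ be disjoint, and let $s,s'\ge0$. Suppose that the edges in $\Lam\setminus Z$ are independent, and that an edge not contained in $S_1$ or in $S_2$ is open with probability at least $s$ if it touches $S_1$, at least $s+s'$ if it touches $S_2$ but not $S_1$, and at least $p_c+s+s'$ otherwise. Then, for a constant $c_0=c_0(d)>0$,
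$$ P(S_1\nlra S_2\hbox{ in }\Lam\setminus Z)\le\exp\Big(-\tfrac12ss'\big(c_0\ell^{2-d}\Cap'(S_1)\Cap'(S_2)-|Z|\big)\Big). $$
\end{lemma}

\proof For $T\subset S$ let $\partial T$ be the set of pairs of neighbours $(w,u)$ with $w\in T$ and $u\in S\setminus T$. We use two facts. First, let $m$ be a measure on $T$ with $\sum_vm(v)\tau(v,\cdot)\le1$. Splitting a path at its last visit to $T$ and using BK,
\begin{equation}\label{simon}
 \sum_vm(v)\tau^S(v,y)\le\sum_{(w,u)\in\partial T}\tau^{S\setminus T}(u,y),\qquad y\in S\setminus T.
\end{equation}
Second, suppose that we increase the parameters of all edges in $S$ at unit speed. Using Russo's formula, and conditioning on the set $T$ of vertices joined to $X$,
\begin{equation}\label{russo}
 -\frac{d}{dt}\log P_t(X\nlra X'\hbox{ in }S)\ge\min_{X\subset T\subset S\setminus X'}\ \sum_{(w,u)\in\partial T}P_t(u\lra X'\hbox{ in }S\setminus T).
\end{equation}

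Let $m_1,m_2$ attain $\Cap'(S_1),\Cap'(S_2)$. Start with parameter $0$ on the edges touching $S_1\cup S_2$, and $p_c$ elsewhere. Increase by $s'$ the parameters of the edges not touching $S_1$. Let $S_2\subset S\subset\Lam\setminus(Z\cup S_1)$ and $y\in S$. By \eqref{russo} with $X=S_2$, $X'=\{y\}$, and \eqref{simon}, we now have
\begin{equation}\label{inner}
 P(y\lra S_2\hbox{ in }S)\ge1-e^{-s'\phi}\ge\tfrac12s'\phi,\quad\hbox{where }\phi=\sum_{v'}m_2(v')\tau^S(y,v')\le1.
\end{equation}
(This is trivial if $y\in S_2$.) Next increase all parameters by $s$, and use \eqref{russo} in $\Lam\setminus Z$ with $X=S_1$, $X'=S_2$. By \eqref{inner} for $S=\Lam\setminus(Z\cup T)$, followed by \eqref{simon} for $m_1$, the right side of \eqref{russo} is at least
$$ \tfrac12s'\sum_{v,v'}m_1(v)m_2(v')\tau^{\Lam\setminus Z}(v,v'). $$
Finally $\tau^{\Lam\setminus Z}(v,v')\ge c_0\ell^{2-d}-\sum_{z\in Z}\tau(v,z)\tau(z,v')$, by \eqref{CH} and BK. \qed

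Couple all percolation parameters using independent uniform labels on the edges. Let $G\subset\Lam$ be an independent set of {\sl marks}, containing each vertex independently with probability $\ell^{-4}$. Given $\gamma\in(0,\frac14]$, let $\om_1$ be the configuration in $\Lam$ at $p_1=p-\gamma\eps$, and let $U$ be the union of the $\om_1$-clusters which contain a mark. We first show that most of $\sA_{L_1}$ lies in $U$.

\begin{lemma}\label{attach}
For each $\eta>0$ there are $\gamma$ and $L_1$ such that, for every $L\ge L_1$,
$$ \bP\big(|\sA_{L_1}\cap\Lam_{3\ell}\setminus U|>\eta\vol\big)\le\eta. $$
\end{lemma}

\proof Let $\delta>0$ be small. In this proof $c,C$ depend only on $d$. Let $U_c$ be the set of vertices joined to $G$ in $\Lam$ at $p_c$. For $x\in\Lam_{4\ell}$, the number of marks joined to $x$ has first and second moments of order $\ell^{-2}$, by \eqref{T}, \eqref{CH} and the tree bound. So $\bP(x\in U_c)\asymp\ell^{-2}$. By BK and the tree bound,
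$$ \bP(x,y\in U_c)\le\bP(x\in U_c)\bP(y\in U_c)+C\ell^{-2}\br{x-y}^{4-d}. $$
Thus $|U_c\cap\Lam_{4\ell}|$ has mean of order $\ell^{d-2}$ and variance $O(\ell^{d+2})=o(\ell^{2d-4})$. Also the sum of $\br{x-y}^{2-d}$ over $x,y\in U_c\cap\Lam_{4\ell}$ has mean at most $C\ell^{d-2}$. Keeping the half of the points $x$ for which the sum over $y$ is smallest, we deduce that with probability at least $1-\delta$
\begin{equation}\label{capU}
 \Cap'(U_c)\ge c\delta\ell^{d-2}.
\end{equation}

Take $K$ and $\sR$ from Lemma \ref{reg}, with $\delta$ for $\eta$. Let $V\ge2$, take $M$ and $L_1$ from Lemma \ref{growth} for $V$ and $\delta$, and put $\gamma=\delta/M$. Let $\sC_2(x)$ be the cluster of $x$ in $\Lam$ at $p-2\gamma\eps$. Given $\om$, an open path of length at most $MR^2$ fails to be open at this parameter with probability at most $C\delta$. Apply this to geodesics in $H=\Lam_{L_1R}(x)$. It follows that, apart from a set of mean size $C\delta\vol$, every $x\in\sA_{L_1}\cap\Lam_{3\ell}$ has $|\sC_2(x)\cap\Lam_{4\ell}|\ge VMR^4/2$.

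The sets $\sC_2(x)\cap\Lam_{4\ell}$ partition $\Lam_{4\ell}$. By Lemma \ref{reg}(a), those which are this large but have fewer than half their points in $\sR$ have total mean size at most $C\delta\vol$. So by Lemma \ref{reg}(b), apart from a set of mean size $C\delta\vol$, every $x\in\sA_{L_1}\cap\Lam_{3\ell}$ satisfies
\begin{equation}\label{capC}
 |\sC_2(x)|\ge R^4,\qquad\Cap'(\sC_2(x))\ge cVMR^4/K.
\end{equation}
For each $x$ the event \eqref{capC} has probability at most $CR^{-2}$.

Condition on $G$, $U_c$ and $\sC_2(x)$, and suppose \eqref{capU} and \eqref{capC} hold. If $\sC_2(x)$ meets $U_c$ then $x\in U$. Otherwise Lemma \ref{connect} applies to $\om_1$, with $S_1=\sC_2(x)$, $S_2=U_c$, $Z=\emptyset$, $s=\gamma\eps$ and $s'=\eps/2$. It shows that $x\notin U$ with conditional probability at most $\exp(-c\delta^2V/K)$, and we choose $V$ to make this less than $\delta$. By Markov's inequality the probability in the lemma is at most $\delta+C\delta/\eta$. \qed

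It is important that $\gamma$ does not depend on $L$. We now use a union bound over cuts, as in Ajtai, Koml\'os and Szemer\'edi \cite{AKS}; see \cite{HN} for a near-critical argument of this kind on the hypercube.

\begin{lemma}\label{conc}
Fix $\eta$, $\gamma$, and a set $\sR$ as in Lemma \ref{reg}. For each large $L$ there exists $C$ such that the following holds with probability at least $1-\eta$. For every $f:\Lam\to\bR$, some interval of length $(CR^{8-d}\sE_\Lam(f))^{1/2}$ contains $f(x)$ for all but $2\eta\vol$ points $x\in U\cap\sR\cap\Lam_{3\ell}$.
\end{lemma}

\proof By Lemma \ref{reg}(b) there exists $\kappa>0$, independent of $L$, such that every subset of $\sR\cap\Lam_{3\ell}$ with at least $\eta\vol/2$ points has capacity at least $\kappa\ell^{d-2}$. Put $z=c_0\kappa^2\ell^{d-2}/10$. We first remove three parts of $U$, each of size at most $z$. Each event that we require below will have probability at least $1-\eta/10$.

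{\sl Cells.} Let $r=MR^2$. Assign each $y\in U$ to its nearest mark for the graph metric of $\om_1$, breaking ties by a fixed order, provided that this mark is within distance $r$. The points assigned to one mark form a {\sl cell}. Call a cell {\sl large} if it has at least $R^4$ points. By Lemma \ref{balls}(b), the mean number of large cells is at most $C\ell^{d-4}R^{-2}=CL^2\ell^{d-6}$, and the mean total size of the other cells is at most $C\ell^{d-4}R^2=CL^{-2}\ell^{d-2}$, with $C=C(d)$. So for large $L$ we may assume that the small cells have total size at most $z$, and that there are at most $CL^2\ell^{d-6}/\eta$ large cells.

Let $F(M)$ be the set of $y\in\Lam$ whose $\om_1$-height is at least $MR^2$, and which have no mark within $\om_1$-distance $MR^2$. By Lemma \ref{growth},
\begin{equation}\label{far}
 \bP(y\in F(M))\le\delta(M)R^{-2},\qquad\hbox{where $\delta(M)\to0$ as $M\to\infty$, for fixed $L$.}
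\end{equation}
Points of $U$ in no cell lie in $F(M)$. We choose $M$ so that we may assume there are at most $z$ of them. Since $\bP(y\in U)\le\bP(\hgt(y)\ge R^2)+\ell^{-4}\bE|B(y,R^2)|\le CR^{-2}$, we may also assume $|U|\le CR^{d-2}$.

{\sl Links.} Let $\om^*$ agree with $\om$ on the edges touching $U$, and with $\om_1$ on the other edges of $\Lam$. A {\sl link} is an $\om^*$-open path with its ends in $U$ and no other vertex in $U$. Call an edge {\sl long} if it is $\om$-open and joins a point $w\in U$ to a point $u\in F(M')\setminus U$. Given that the $\om_1$-cluster of $u$ is a particular unmarked set, $w\in U$ has conditional probability at most $CR^{-2}$. The edge is $\om_1$-closed, so it is $\om$-open with conditional probability at most $C\eps$. By \eqref{far}, the mean number of long edges is at most $C\delta(M')R^{d-6}$. By Lemma \ref{balls}(a), the sum of the squared sizes of the cells has mean at most $CR^{d+2}$. So by Cauchy--Schwarz, for large $M'$ we may assume that the cells touching a long edge have total size at most $z$. A link from any other cell ends within $d_\Lam$-distance $M'R^2+2$ of its start.

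{\sl Cuts.} Condition on $G$, $U$, and the $\om_1$-states of the edges touching $U$. Consider the partitions $U=S_1\cup S_2\cup Z$ in which $S_1,S_2$ are unions of large cells, $\Cap'(S_i)\ge\kappa\ell^{d-2}$, and $|Z|\le5z$. Lemma \ref{connect} applies to $\om^*$ with $s=s'=\gamma\eps/2$. So for each such partition, the probability that no link joins $S_1$ to $S_2$ is at most
$$ \exp(-c\gamma^2\eps^2\kappa^2\ell^{d-2})\le\exp(-c'\gamma^2\kappa^2L^4\ell^{d-6}). $$
The number of partitions is at most $\exp(CL^2\ell^{d-6}/\eta)$. Here $c',C$ depend only on $d$. So for large $L$ we may assume that in every such partition a link joins $S_1$ to $S_2$.

{\sl Oscillation.} Put $r'=2r+M'R^2+2$. By Lemma \ref{balls}(a), for large $V$ we may assume that at most $z/2$ points $x\in\Lam$ have $|B_\Lam(x,2r')|>VR^4$. Each edge lies in $B_\Lam(x,r')$ for at most $VR^4$ of the remaining points $x$. Given $f$, call $x$ {\sl rough} if $|f(y)-f(x)|>\lambda$ for some $y\in B_\Lam(x,r')$, where $\lambda^2=2r'VR^4\sE_\Lam(f)/z$. Note that $\lambda^2\le CR^{8-d}\sE_\Lam(f)$. By Cauchy--Schwarz along a geodesic, the ball about a rough point carries energy more than $\lambda^2/r'$. So there are at most $z$ rough points. We discard the cells in which all points are rough. On each cell that is still left, together with the ends of the links from it, $f$ oscillates by at most $2\lambda$.

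Suppose now that $S_-,S_+\subset U\cap\sR\cap\Lam_{3\ell}$ each have at least $\eta\vol$ points, and that $\min_{S_+}f-\max_{S_-}f>J\lambda$. As $|U|\le Cz$, if the constant $J$ is large enough there is a level $\alpha$ strictly between these two values with $|\{x\in U:|f(x)-\alpha|\le4\lambda\}|\le z$. Discard also the remaining cells which meet $\{|f-\alpha|\le2\lambda\}$; their total size is at most $z$. Let $Z$ be everything removed from $U$, so that $|Z|\le5z$. Each surviving cell lies in $\{f<\alpha-2\lambda\}$ or in $\{f>\alpha+2\lambda\}$. Let $S_1$ and $S_2$ be the unions of the cells of these two types. No link joins $S_1$ to $S_2$. But $S_1\supset S_-\setminus Z$, $S_2\supset S_+\setminus Z$, and $5z\le\eta\vol/2$ for large $L$, so $\Cap'(S_i)\ge\kappa\ell^{d-2}$. This is a contradiction. The lemma follows on taking for $S_\pm$ the $\lceil\eta\vol\rceil$ points at which $f$ is highest and lowest. \qed

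The exceptional set in Lemma \ref{conc} depends on $f$. We remove this dependence by a simple case of the factorization theorem of Nikishin and Maurey \cite{Ma}.

\proofof{Proposition \ref{box}} Since $\Ci\subset\sA_{L_1}$, (i) follows from Lemma \ref{reg}(c). Let $X=\sA_{L_1}\cap\Lam_{3\ell}$. We may assume that $0<|X|\le CR^{d-2}$. Apply Lemmas \ref{reg}(a), \ref{attach} and \ref{conc} with a small multiple of $\eta$, and write $\Theta(f)=CR^{8-d}\sE_\Lam(f)$ and $\varrho=\eta\vol/(16|X|)$. We obtain that, for every $f$, the inequality $|f(x)-f(y)|^2\le\Theta(f)$ holds for all but a fraction $\varrho$ of the pairs $(x,y)\in X^2$.

Let $f$ be a centred Gaussian vector on $\Lam$ with $E\Theta(f)\le1$. If $E|f(x)-f(y)|^2>16$, then $|f(x)-f(y)|^2>4\ge\Theta(f)$ with probability at least $1/4$. So at most a fraction $4\varrho$ of the pairs have variance above $16$. Apply the minimax theorem to the convex set of such covariances, and the compact convex set of functions $w:X^2\to[0,1]$ with mean at least $1-4\varrho$. It gives a single $w$ such that, for all $f$,
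$$ |X|^{-2}\sum_{x,y\in X}w(x,y)|f(x)-f(y)|^2\le16\,\Theta(f). $$
Let $\sG$ be the set of $x$ for which $w(x,\cdot)$ has mean at least $3/4$. Then $|X\setminus\sG|\le16\varrho|X|=\eta\vol$. If $x,x'\in\sG$ then $w(x,\cdot)\wedge w(x',\cdot)$ has mean at least $1/2$, so
$$ |f(x)-f(x')|^2\le\frac4{|X|}\sum_y\big(w(x,y)|f(x)-f(y)|^2+w(x',y)|f(x')-f(y)|^2\big). $$
Summing over $x,x'\in\sG$ gives $\sum_\sG|f-f_\sG|^2\le64|X|\Theta(f)\le CR^6\sE_\Lam(f)$. \qed

\section{Coarse graining}

\proofof{Theorem \ref{poinc}} Apply Proposition \ref{box} with a small $\eta'$ and a large box. Pack $\Lam_{3\ell}$ with disjoint translates $T$ of $\Lam_{L/\sqrt\eps}$. When (ii) holds, the proportion of these in which $\sG$ omits more than $\eta\eps^{1-d/2}$ points of $\Ci$ is at most $C(d)L^d\eta'/\eta$. In any other translate the set $\sG\cap\Ci\cap T$ has the required properties. By translation invariance, the probability that such a set exists is the same for each translate. So it is at least $1-\eta'-C(d)L^d\eta'/\eta$. \qed

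Fix the parameters of Proposition \ref{box}, with $\eta$ small, and let $Q_z=2\ell z+[-\ell,\ell)^d$. Call $z\in\bZ^d$ {\sl good} if the translate by $2\ell z$ of the event (i)--(ii) occurs, and let $\sG_z$ be a translation covariant choice of the set in (ii). The good sites form a process with a range of dependence depending only on $d$.

We use some standard facts about such processes at high density. They follow from \cite{LSS}, a Peierls bound, and the construction of detours around bad $*$-clusters in \cite{AP}. The good sites have a unique infinite component $\sI$, and $\bP(0\notin\sI)\to0$ as $\eta\to0$. Let $z^*$ be the nearest site of $\sI$ to $z$, with ties broken covariantly. Let $\rho_z\ge1$ be the least radius such that $z^*$ is joined in $\sI\cap\Lam_{\rho_z}(z)$ to $y^*$ for every neighbour $y$ of $z$. Then each moment of $\rho_z$ is bounded by a constant depending only on $d$.

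If $z,z'$ are good neighbours, then $|\sG_z\cap\sG_{z'}|\ge c_1\vol/2$. Therefore
\begin{equation}\label{nbr}
 |f_{\sG_z}-f_{\sG_{z'}}|^2\le CR^{8-d}\sE_{\Lam_{10\ell}(2\ell z)}(f).
\end{equation}
By (ii), each $\sG_z$ lies in a single cluster. So $\sG_z\subset\Ci$ for $z\in\sI$, and
$$ \bE|Q_0\cap\sA_{L_1}\setminus\Ci|\le\eta\vol+\bE(|Q_0\cap\sA_{L_1}|;0\notin\sI). $$
By Lemma \ref{reg}(c), the last term is at most $C(d)(\eta+\bP(0\notin\sI))\vol$ if $L_1$ and $L$ are large. As $\eta$ is arbitrary,
\begin{equation}\label{local}
 \lim_{L\to\infty}\ \limsup_{p\downarrow p_c}\ R^2\,\bP(0\in\sA_L\setminus\Ci)=0.
\end{equation}
Using Lemma \ref{reg}(c) again, for each $\delta>0$ and all cubes $Q$ of side at least $C(\delta)R$,
\begin{equation}\label{dens}
 \bE\big|\mu(\Ci\cap Q)-a|Q|\big|\le\delta a|Q|.
\end{equation}

From now on we keep one choice of these blocks, so that $\ell\asymp R$. Extend functions on $\Ci$ by zero. Let $\sE_y(f)$ be the energy of $f$ on the open edges touching $Q_y$, let $\sE(f)$ be the total energy, and set
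$$ \bar f(z)=f_{\sG_{z^*}},\qquad \sE^*_z(f)=\sum_y\br{y-z}^{-d-1}\sE_y(f),\qquad w_z=C\rho_z^{2d+1}. $$
Summing \eqref{nbr} along a path of at most $C\rho_z^d$ good sites gives, for the discrete gradient of $\bar f$,
\begin{equation}\label{grad}
 |\nabla\bar f(z)|^2\le w_zR^{8-d}\sE^*_z(f).
\end{equation}
Note that $\sum_z\sE^*_z(f)\le C\sE(f)$. Write $g(x,y)=\int_0^\infty q_t(x,y)\,dt$ for the Green's function.

\begin{proposition}\label{global}
For each $\eta>0$ there exist $C_\eta$ and a random set $\sG^\eta\subset\Ci$, covariant under translations by $2\ell\bZ^d$, such that
\begin{gather}
 \bE|Q_z\cap\Ci\setminus\sG^\eta|\le\eta R^{d-2},\qquad|Q_z\cap\sG^\eta|\le C_\eta R^{d-2},\label{G1}\\
 \sum_{x\in Q_z\cap\sG^\eta}|f(x)-\bar f(z)|^2\le C_\eta R^6\sE^*_z(f)\quad\hbox{for all }f,\label{G2}
\end{gather}
and, for all $x\in\Ci$ and all finite $S\subset\sG^\eta$,
\begin{equation}\label{green}
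 \sum_{y\in S}g(x,y)\le C_\eta R^6\big(\log R+(|S|/R^{d-2})^{2/d}\big).
\end{equation}
\end{proposition}

\proof Take $\sR$ from Lemma \ref{reg}, so that $\bE|Q_0\cap\Ci\setminus\sR|\le\eta R^{d-2}/3$. Consider the event that $\rho_0\le\rho$, that $\sup_{n\ge1}n^{-d}\sum_{y\in\Lam_n}w_y\le\rho$, and that Theorem \ref{poinc} provides a set $\sG$, in a box containing $\Lam_{(2\rho+3)\ell}$, which omits at most $\delta R^{d-2}$ points of $\Ci$ in that box. By the maximal ergodic theorem, this event has probability as close to $1$ as we wish if $\rho$ is large. On it we put $\sG^\eta\cap Q_0=\sG\cap\sR\cap Q_0$, and otherwise we leave this set empty. The other blocks are treated in the same way. For $\rho$ large and $\delta$ small, \eqref{G1} holds. Also $\sG$ contains half of $\sG_{0^*}$, so $|f_\sG-\bar f(0)|^2\le CR^{8-d}\sE_0^*(f)$, and \eqref{G2} follows.

Let $f\ge0$ have finite support, and let $f\ge1$ on a set $S\subset\sG^\eta$ with $j$ points. We claim that
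\begin{equation}\label{isocap}
 \sE(f)\ge cR^{-6}j\,\min\{1,(j/R^{d-2})^{-2/d}\}.
\end{equation}
If half of $S$ lies in blocks with $\bar f\le1/2$, this follows from \eqref{G2}. Otherwise the set $S'$ of blocks which meet $S$ and have $\bar f>1/2$ satisfies $|S'|\ge cj/R^{d-2}$. We then use the maximal function of the weights, an idea due to Ba and Mathieu \cite{BM}. Since $\bar f$ has finite support, $\bar f(z)\le C\sum_y\br{z-y}^{1-d}|\nabla\bar f(y)|$. For $z,z'\in S'$, summing over dyadic shells about $z$ and $z'$ gives $\sum_yw_y\br{z-y}^{1-d}\br{z'-y}^{1-d}\le C\rho\br{z-z'}^{2-d}$. So by Cauchy--Schwarz and \eqref{grad},
$$ |S'|^2\le C\sum_yw_y^{-1}|\nabla\bar f(y)|^2\sum_{z,z'\in S'}\br{z-z'}^{2-d}\le CR^{8-d}\sE(f)|S'|^{1+2/d}. $$
This proves \eqref{isocap}.

Let $g'$ be the Green's function killed outside a finite set. Then $f=(g'(x,\cdot)/s)\wedge1$ has $\sE(f)\le1/s$. By \eqref{isocap}, the $j$th largest value of $g'(x,\cdot)$ on $\sG^\eta$ is at most $CR^6j^{-1}\max\{1,(j/R^{d-2})^{2/d}\}$. Summing over $j\le|S|$, and letting the finite set increase, gives \eqref{green}. \qed

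\section{Central limit theorem}

We need to homogenize uniformly in $p$. The coordinate functions have energy of order $1$ per site, whereas the effective conductivity is of order $R^{-6}$. We begin by constructing substitutes whose energy has the correct order, and does not concentrate on small sets.

\begin{lemma}\label{coord}
There are random functions $h:\bZ^d\to[0,\infty)$ and $W:\bZ^d\to\bR^d$, covariant under the automorphisms of the lattice, and determined at $x$ by the edges in $\Lam_{13R}(x)$, with the following properties.

\noindent(a) $\|W(x)-x\|\le12R$, and $\|W(x)-W(y)\|\le h(x)\wedge h(y)$ if $\{x,y\}$ is open.

\noindent(b) $\bE h(0)^2\le CR^{-6}$, and the variables $R^{6-d}\sum_{x\in\Lam_R}h(x)^2$ are uniformly integrable as $p\downarrow p_c$.

\noindent(c) For each $\delta>0$ there are $L_2,C$ and a stationary set $\sT'$ with $\bE(h(0)^2;0\in\sA_{L_2}\setminus\sT')\le\delta R^{-6}$, such that for all $u$ and $n$
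$$ \sum_{x\in\sT'\cap\Lam_{n-L_2R}}h(x)^2u(x)^2\le CR^{-4}\sum_{x\in\Lam_n}u(x)^2+CR^2\sE_{\Lam_n}(u). $$
\end{lemma}

\proof Let $\sigma(x)$ be the least $s$ such that $x$ lies on an open self-avoiding path whose two halves both reach distance $R$ from $x$, one of them within $s$ steps. Put $h=4R/\sigma$, with $h=0$ if there is no such path. Give an open edge $\{x,y\}$ length $h(x)\wedge h(y)$, and let $d_h$ be the resulting distance.

Cut an open self-avoiding path from $x$ at the first times it reaches distances $2R,4R,\dots$ from $x$. On each complete piece except the first and the last, $\sigma$ is at most the number of steps of the piece. So such a piece has $d_h$-length at least $4R$, and $d_h(x,y)\ge2\|x-y\|-12R$. Set
$$ W_i(x)=\tfrac12\min_y\big(y_i+d_h(x,y)\big)+\tfrac12\max_y\big(y_i-d_h(x,y)\big). $$
Only paths in $\Lam_{12R}(x)$ matter here, and (a) follows. By BK and Lemma \ref{balls}(c), $\bP(\sigma(0)<\infty)\le CR^{-4}$, and $\bP(\sigma(0)\le s)\le CR^{-4}e^{-cR/\sqrt s}$ for $s\le R^2$. Hence $\bE h(0)^2\le CR^{-6}$, and $\bE(h(0)^2;\sigma(0)\le\alpha R^2)\le\delta R^{-6}$ if $\alpha$ is small.

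Let $r=MR^2$. Let $\sT$ be the set of $x$ lying on an open self-avoiding path whose two halves both reach distance $R/2$ from $x$ within $r$ steps. Then $\bP(0\in\sT)\le CR^{-4}$. If $\sigma(0)<\infty$ and $0\notin\sT$, there are at least $r$ points $y$ for which a connection $0\lra y$ in $\Lam_R$, an $(R/2)$-arm from $y$, and an $R$-arm from $0$ occur disjointly. By \eqref{chi} this has probability at most $CR^{-4}/M$. So for large $M$
\begin{equation}\label{trunc}
 \bE\big(h(0)^2;\ 0\notin\sT\hbox{ or }h(0)^2>MR^{-2}\big)\le2\delta R^{-6}.
\end{equation}

We claim that
\begin{equation}\label{two}
 \sum_{x\in\Lam_{R/8}}\bP(0,x\in\sT,\ d_\om(0,x)\le4r)\le C_MR^{-2}.
\end{equation}
Let $\gamma$ and $\gamma'$ be the paths for $0$ and $x$, with the halves of $\gamma$ stopped at distance $R/2$ from $0$, and those of $\gamma'$ at distance $R/8$ from $x$. Suppose first that at most one half of $\gamma'$ meets $\gamma$, or that both halves first meet $\gamma$ on the same half of $\gamma$. Then there are three edge-disjoint open paths: an $(R/2)$-arm from $0$, a path from $0$ to $x$ of length at most $6r$, and an $(R/8)$-arm from $x$. This contributes at most $C_MR^{-2}R^2R^{-2}$. In the remaining case, let $w$ be one of the two first meeting points. Then $0,w,x$ lie on an open cycle of length at most $4r$, and there is an edge-disjoint $(R/4)$-arm from $w$. This contributes at most $C_MR^{-2}\sum_{w,x}\br w^{2-d}\br{w-x}^{2-d}\br x^{2-d}\le C_MR^{-2}$, proving \eqref{two}.

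If $d_\om(x,y)>2r$, the events $x\in\sT$ and $y\in\sT$ can only occur disjointly. So for a cube $Q$ of side $R/8$, \eqref{two} gives $\bE|\sT\cap Q|^2\le C_M(R^{2d-8}+R^{d-2})\le C_MR^{2d-8}$. With \eqref{trunc} this proves (b).

Let $\sT'$ be the set of $x\in\sT$ with $h(x)^2\le MR^{-2}$ which satisfy the three conditions
$$ B(x,4r)\subset\Lam_{L_2R-1}(x),\qquad|B(x,2r)|\ge\beta R^4,\qquad|\sT\cap B(x,4r)\cap\Lam_{R/8}(x)|\le VR^2. $$
Suppose $0\in\sT\cap\sA_{L_2}$. If the first condition fails, follow one half of $\gamma$ up to the last visit to $\gamma$ of a short $L_2R$-arm, and then follow that arm. This gives an $L_2R$-arm of length at most $5r$, edge-disjoint from the other half of $\gamma$. The probability is at most $C_ML_2^{-2}R^{-4}$. If the first condition holds and the second fails, then $\hgt(0)\ge4r$, and for some $k\in[r,2r]$ the sphere $\Sigma_k$ has at most $\beta R^2$ points. The event $0\in\sT$ is $\sF_r$-measurable, in the notation of Lemma \ref{growth}. Stopping at the first such $k$ and using Lemma \ref{balls}(b), we get a probability at most $C\beta R^{-4}$. By \eqref{two} the third condition fails with probability at most $C_MR^{-4}/V$. So for suitable $L_2,\beta,V$ we have $\bE(h(0)^2;0\in\sA_{L_2}\setminus\sT')\le3\delta R^{-6}$.

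For $x\in\sT'$,
$$ u(x)^2\le\frac2{\beta R^4}\sum_{y\in B(x,2r)}u(y)^2+4r\,\sE_{B(x,2r)}(u). $$
By the first and third conditions, each vertex lies in $B(x,2r)$ for at most $CL_2^dVR^2$ points $x\in\sT'$. Summing over $x$ gives (c). \qed

We now use subadditive energies, as in Dal Maso and Modica \cite{DM}. For $n=2^jR$ define a random symmetric matrix $\nu_j$ by
$$ e\cdot\nu_je=R^6(2n)^{-d}\min\big\{\sE_{\Lam_n}(f):f(x)=e\cdot W(x)\hbox{ when }\|x\|=n\big\}. $$
By symmetry $\bE\nu_j=s_j(p)I$ for some $s_j(p)\le C$. Patching minimizers shows that, for $i\le j$, $\nu_j$ is at most the average $\nu_{ij}$ of $2^{d(j-i)}$ translates of $\nu_i$. So $s_j(p)$ decreases in $j$.

Given a sequence $p\downarrow p_c$, pass to a subsequence along which $aR^2\to a_*\in(0,\infty)$ and $s_j(p)\to s_j$ for each $j$. Put $s_*=\lim_js_j$. Until the end of this section, limits in $p$ are along this subsequence. For fixed $i$, the translates of $\nu_i$ are uniformly integrable, by Lemma \ref{coord}(b), and have a bounded range of dependence. Also $\bE\,{\rm tr}(\nu_{ij}-\nu_j)=d(s_i(p)-s_j(p))$. Hence
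\begin{equation}\label{nu}
 \lim_{j\to\infty}\limsup_p\bE|\nu_j-s_*I|=0.
\end{equation}

Write $\en(f)=\frac12\bE\big(\sum_y\om_{0y}|f(y)-f(0)|^2;0\in\Ci\big)$ for the mean energy per site, and let $T_x$ be the shift on configurations. Let $|e|=1$. Patch the minimizers on $\Ci$ over the cubes $y+2nz+\Lam_n$, $z\in\bZ^d$, and average over the offset $y$. By convexity and the maximum principle, we obtain a function
\begin{equation}\label{test}
 V(x)=e\cdot x+\psi(T_x\om),\qquad\hbox{with }|\psi|\le C2^jR,\quad R^6\en(V)\le s_j(p).
\end{equation}
For $e=e_1$ we have $\bE(\bar V(e_1)-\bar V(0))=2\ell$. So \eqref{grad} and Cauchy--Schwarz give $R^2\le CR^{8-d}R^d\en(V)$. Therefore $s_*>0$.

\begin{lemma}\label{glue}
Given $\delta>0$ and $A\ge1$, there exists $\beta>0$ such that for each large $j$, with $n=2^jR$, the following holds with probability at least $1-\delta$ when $p$ is close to $p_c$. If $|e|\le A$, and $|f(x)-e\cdot x|\le\beta n$ for all but $\beta R^{-2}n^d$ points $x\in\Ci\cap\Lam_n$, then
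$$ \sE_{\Ci\cap\Lam_n}(f)\ge(s_*|e|^2-\delta)R^{-6}(2n)^d. $$
\end{lemma}

\proof We may assume that the energy is at most $s_*A^2R^{-6}(2n)^d$. Extend $f$ by giving each finite cluster the value of $e\cdot x$ at one of its points. This adds no energy. Let $\alpha>0$ be small, and put
$$ f_0=e\cdot W,\qquad\phi=\min\{3\alpha n,(n-12R-\|W\|)_+\}. $$
Let $\tilde f$ be the median of $f$, $f_0-\phi$ and $f_0+\phi$. Then $\tilde f=f_0$ on the boundary of $\Lam_n$. For large $j$, Lemma \ref{coord}(a) gives
$$ (e\cdot\nu_je)R^{-6}(2n)^d\le\sE_{\Lam_n}(\tilde f)\le\sE_{\Lam_n}(f)+C_A\sum_{x\in X_1\cup X_2}h(x)^2, $$
where $X_1=\Lam_n\setminus\Lam_{(1-4\alpha)n}$ and $X_2=\{x\in\Lam_{(1-4\alpha)n}:|f(x)-f_0(x)|>3\alpha n\}$.

Apply Lemma \ref{coord}(c) with $\alpha$ for $\delta$. For large $j$ we have $X_2\subset\sA_{L_2}$. The sum of $h^2$ over $X_1$ and over $\Lam_n\cap\sA_{L_2}\setminus\sT'$ has mean at most $C\alpha R^{-6}n^d$. Fix $\alpha$ so that, with probability at least $1-\delta/4$, these sets contribute at most $\delta R^{-6}(2n)^d/4$.

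For $X_2\cap\sT'$ use the function $u=\min\{1,(|f-f_0|/(\alpha n)-2)_+\}$, which equals $1$ on $X_2$. It vanishes unless $|f(x)-e\cdot x|>\alpha n$. Let $\beta\le\alpha$. By the hypothesis, and \eqref{local} for the finite clusters, with high probability this happens at no more than $2\beta R^{-2}n^d$ points if $j$ is large. By Lemma \ref{coord}(b), with probability at least $1-\delta/4$ we have $\sE_{\Lam_n}(u)\le Cn^{d-2}R^{-6}$. So Lemma \ref{coord}(c) bounds the sum of $h^2$ over $X_2\cap\sT'$ by $C(\beta+4^{-j})R^{-6}n^d$. Take $\beta$ small and $j$ large, and use \eqref{nu}. \qed

Let $\bQ$ be the probability measure $a^{-1}\mu_01_{\{0\in\Ci\}}\bP$. It is reversible for the environment seen from the walk, and its density with respect to $\bP_0$ lies in $[1/2d,2d]$.

\begin{lemma}\label{liminf}
Let $\vartheta=\vartheta(p)\in\bR^d\setminus\{0\}$ have a fixed direction, with $R|\vartheta|\to0$. Let $\phi=\phi_p$ be uniformly bounded complex functions of $\om$, and put $f(x)=|\vartheta|^{-1}e^{i\vartheta\cdot x}\phi(T_x\om)$. If $R^6\en(f)$ is bounded and $\bQ\phi\to m$, then $\liminf R^6\en(f)\ge s_*|m|^2$.
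\end{lemma}

\proof We may pass to subsequences. We have $\bE\sE_z^*(f)\le CR^{d-6}$ for all $z$. Set $\Phi_p(z)=(\bar f(z)-\bar f(0))/2\ell$. By \eqref{grad} and H\"older's inequality, $\nabla\Phi_p(z)$ is bounded in $L^{3/2}$. So we may assume that $\Phi_p$ converges in law to a field $\Phi$, with convergence of first moments. Shifting $\nabla\Phi_p$ by $z$ has the same effect on its law as multiplying it by $e^{2i\ell\vartheta\cdot z}$, which tends to $1$. Thus $\Phi$ has stationary integrable increments. By the mean ergodic theorem there is a random $\zeta\in{\mathbb C}^d$ with
\begin{equation}\label{slope}
 E|\Phi(z)-\zeta\cdot z|=o(|z|),\qquad E\zeta=E\nabla\Phi(0).
\end{equation}

Let $F=|\vartheta|f$, which is bounded. By \eqref{G1}, \eqref{G2} and $R|\vartheta|\to0$, for a cube $Q=\Lam_{LR}$ with $L$ fixed we have $\bE\sum_{x\in Q\cap\Ci}|F(x)-\bar F(0)|=o(R^{d-2})$. Since $a|Q|\bQ\phi=\bE\sum_{x\in Q\cap\Ci}\mu_xe^{-i\vartheta\cdot x}F(x)$, taking $L$ large and using \eqref{dens} gives $\bE\bar F(0)\to m$. As
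$$ \bE\Phi_p(e_k)=\frac{e^{2i\ell\vartheta_k}-1}{2\ell|\vartheta|}\,\bE\bar F(0), $$
we obtain $E\zeta=im\vartheta/|\vartheta|$.

Let $n=2^jR$, $J=\lceil n/2\ell\rceil$, and $\zeta^j=(\Phi_p(Je_k)/J)_{k\le d}$. Let $p\downarrow p_c$ and then $j\to\infty$. In this limit $\zeta^j$ converges in law to $\zeta$. By \eqref{slope}, \eqref{G1} and \eqref{G2}, for each $\beta>0$ the number of $x\in\Ci\cap\Lam_n$ with $|f(x)-\bar f(0)-\zeta^j\cdot x|>\beta n$ has mean $o(R^{-2}n^d)$. Apply Lemma \ref{glue} to the real and imaginary parts of $f-\bar f(0)$, and take expectations. Letting $\delta\to0$ gives $\liminf R^6\en(f)\ge s_*E(|\zeta|^2;|\zeta|<A)$. Now let $A\to\infty$, and use $E|\zeta|^2\ge|E\zeta|^2=|m|^2$. \qed

\proofof{Theorem \ref{main}(a)} Write $t=N^2R^6$, so that $N\to\infty$. Fix $\xi\ne0$, and put $\vartheta=\xi/(NR)$ and $s=s_*|\xi|^2/a_*$. Define a bounded nonnegative self-adjoint operator $H$ on $L^2(\bQ)$ by $H\phi=-t\,\sL\big(e^{i\vartheta\cdot x}\phi(T_x\om)\big)(0)$. With $f$ as in Lemma \ref{liminf},
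$$ e^{-uH}1=E^0_\om e^{i\vartheta\cdot Y_{ut}},\qquad\langle\phi,H\phi\rangle=\frac{|\xi|^2}{aR^2}\,R^6\en(f). $$
For $\lambda>0$,
$$ \langle1,(\lambda+H)^{-1}1\rangle=\max_\phi\big\{2\,{\rm Re}\,\bQ\phi-\lambda\bQ|\phi|^2-\langle\phi,H\phi\rangle\big\}. $$
Take $\phi=(\lambda+s)^{-1}e^{i|\vartheta|\psi}$, with $\psi$ from \eqref{test} for $e=\xi/|\xi|$. Letting $p\downarrow p_c$ and then $j\to\infty$, we see that the lower limit of the left side is at least $(\lambda+s)^{-1}$. The maximizer $\phi=(\lambda+H)^{-1}1$ satisfies $|\phi|\le1/\lambda$ and $\langle\phi,H\phi\rangle\le1/\lambda$. So by Lemma \ref{liminf} the upper limit is at most $\max_m\{2|m|-(\lambda+s)|m|^2\}=(\lambda+s)^{-1}$. Hence the spectral measure of $H$ at the function $1$ converges to a point mass at $s$, and
\begin{equation}\label{clt}
 E^0_\om\exp\big(i\xi\cdot R^2Y_t/\sqrt t\,\big)\to\exp(-s_*|\xi|^2/a_*)\quad\hbox{in }L^2(\bQ).
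\end{equation}

The constants $s_*,a_*$ do not depend on the choice of $t(p)$. For fixed $p$, the left side of \eqref{clt} tends to $\exp(-DR^4|\xi|^2/2)$ as $t\to\infty$. Applying \eqref{clt} also to a sequence of times which grows fast enough, we deduce that $D(p)R^4\to2s_*/a_*\in(0,\infty)$. Together with \eqref{clt}, this proves (a) along our subsequence. Every sequence $p\downarrow p_c$ has such a subsequence. So (a) holds, and $D(p)\asymp R^{-4}\asymp\eps^2$. \qed

\section{Local limit theorem}

Continue to write $t=N^2R^6$ with $N\to\infty$, so that $Dt\asymp(NR)^2$, and put $v=R^{d-2}N^d$. It is convenient to randomize the starting point. Let $Q$ be the union of the blocks $Q_z$ with $\|z\|\le N$, and define the law of a pair $(\om,x_0)$ by
$$ \tilde\bE F=\frac1{a|Q|}\,\bE\sum_{x\in Q\cap\Ci}\mu_xF(\om,x). $$
Then $T_{x_0}\om$ has law $\bQ$. By \eqref{dens}, the law of $\om$ is within $o(1)$ of $\bP$ in total variation. Write $q_t=q_t(x_0,\cdot)$ and $\kappa_t=a^{-1}k_t(\cdot-x_0)$, and let $\|\cdot\|_1$ be the norm in $L^1(\Ci,\mu)$.

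Given $T$ large and $\beta$ small, cover $\Lam_{TNR}$ by disjoint cubes $\square$, each made of $\lfloor\beta N\rfloor^d$ blocks and meeting $\Lam_{TNR}$, and call their union $\sW$. Let $\Pi u$ be the $\mu$-average of $u$ on each set $\square\cap\Ci$, and zero outside $\sW$. Thus $\Pi q_t=P^{x_0}_\om(Y_t\in\square)/\mu(\square\cap\Ci)$ on $\square$. We estimate the numerator by Theorem \ref{main}(a), the denominator by \eqref{dens}, and the mass of $\kappa_t$ outside $\sW$ by a first moment bound. This gives
\begin{equation}\label{coarse}
 \|\Pi q_t-\kappa_t\|_1\to0,\qquad P^{x_0}_\om(Y_t\notin\sW)\to0,
\end{equation}
in probability, as $p\downarrow p_c$, then $\beta\to0$, and then $T\to\infty$. In particular $\|\kappa_t\|_1\to1$ in probability.

\proofof{Theorem \ref{main}(b)} Now $N^2/\log R\to\infty$. We first show that $q_{t/2}$ does not concentrate on a small set. Let $S=\{q_{t/2}>K/v\}$, so that $\mu(S)\le v/K$. Following Basu, Hermon and Peres \cite{BHP}, we use a maximal inequality to pass from time averages to a fixed time. Let $P_s$ be the semigroup of $Y$, and $S'=\{\sup_sP_s1_S>\eta\}$. By Stein's maximal theorem \cite{St}, $\mu(S')\le C\mu(S)/\eta^2$. The strong Markov property gives
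$$ P^{x_0}_\om(Y_{t/2}\in S)\le\eta+P^{x_0}_\om(Y_s\in S'\hbox{ for all }s\le t/2). $$
The last term is at most
$$ \frac2t\int_0^{t/2}P^{x_0}_\om(Y_s\notin\sG^\eta)\,ds+\frac2t\sum_{y\in S'\cap\sG^\eta}g(x_0,y)\mu_y. $$
By reversibility and invariance under the translations which tile $\bZ^d$ with copies of $Q$,
$$ \tilde\bE P^{x_0}_\om(Y_s\notin\sG^\eta)=\frac{\bE\mu(Q\cap\Ci\setminus\sG^\eta)}{a|Q|}\le C\eta. $$
Using \eqref{green} for the sum, we obtain
\begin{equation}\label{ui}
 \tilde\bE P^{x_0}_\om(Y_{t/2}\in S)\le C\eta+C_\eta\Big(\frac{\log R}{N^2}+K^{-2/d}\Big).
\end{equation}

Given $\delta>0$, choose $\eta$ and then $K$ so that this is eventually less than $\delta$. Put $F=vP_{t/2}(q_{t/2}1_{S^c})$. Then $0\le F\le K$ and $\tilde\bE\|q_t-F/v\|_1\le\delta$. By the spectral theorem,
$$ \sE(F)\le Kv/t=KR^{d-8}N^{d-2}. $$
Let $c_\square$ be the mean of $\bar F$ over the blocks in $\square$, and let $\eta'>0$. We split $\sum_\square\sum_{x\in\square\cap\Ci}|F(x)-c_\square|$ into three parts. The constants below may depend on $K$ and $T$.

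By \eqref{G1}, the points outside $\sG^{\eta'}$ contribute a term with $\bP$-mean at most $C\eta'v$. By \eqref{G1}, \eqref{G2} and Cauchy--Schwarz,
$$ \sum_{Q_z\subset\sW}\ \sum_{x\in Q_z\cap\sG^{\eta'}}|F(x)-\bar F(z)|\le C_{\eta'}\big(vR^6\sE(F)\big)^{1/2}\le C_{\eta'}v/N. $$
By \eqref{G1}, the $L^1$ Poincar\'e inequality in cubes of $\bZ^d$, and \eqref{grad},
$$ \sum_\square\sum_{Q_z\subset\square}|Q_z\cap\sG^{\eta'}|\,|\bar F(z)-c_\square|\le C_{\eta'}R^{d-2}\beta N\Big(\sum_{Q_z\subset\sW}w_z\Big)^{1/2}\big(R^{8-d}\sE(F)\big)^{1/2}, $$
and the right side has $\bP$-mean at most $C_{\eta'}\beta v$. These bounds do not depend on $x_0$.

Since $\Pi$ is a contraction in $L^1(\mu)$ and fixes constants on each cube,
$$ \|(q_t-\Pi q_t)1_\sW\|_1\le2\|q_t-F/v\|_1+\frac{4d}v\sum_\square\sum_{x\in\square\cap\Ci}|F(x)-c_\square|. $$
Choosing in turn $\delta$, $\eta'$ and $\beta$ small, we see that for fixed $T$ the left side tends to $0$ in probability as $p\downarrow p_c$ and then $\beta\to0$. With \eqref{coarse} this gives $\|q_t-\kappa_t\|_1\to0$. So $\Delta_t\to0$ in $\bQ$-probability, and hence in $\bP_0$-probability. \qed

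\proofof{Theorem \ref{main}(c)} Now $N^2=o(\log R)$, and the walk starts at $0$. We show that it remains in a small ball, using a Carne--Varopoulos bound for a metric carried by the backbone.

Let $\sM$ be the set of midpoints of open self-avoiding paths of length $2R^2$. By BK and Lemma \ref{balls}(d), $\bP(0\in\sM)\le CR^{-4}$. Give an open edge length $1$ if both its ends are in $\sM$, and length $0$ otherwise. Let $\phi(y)$ be the resulting distance from $0$ to $y$, so that $\phi(y)\ge d_\om(0,y)-2R^2$. Put $I_t=\int_0^t1_\sM(Y_s)\,ds$. By stationarity under $\bQ$,
\begin{equation}\label{It}
 \bQ E^0_\om I_t=t\,\bQ(0\in\sM)\le CtR^{-2}=o(R^4\log R).
\end{equation}

Let $M_t=\phi(Y_t)-\phi(Y_0)-\int_0^t\sL\phi(Y_s)\,ds$. For $|\lambda|\le1$, $\exp(\lambda M_t-\lambda^2I_t)$ is a supermartingale. As in Lyons and Zheng \cite{LZ}, let $\hat M_t$ be the same functional of the path reversed in time. On $\{Y_0=0,Y_t=y\}$ we have $M_t-\hat M_t=2\phi(y)$, and $I_t$ is unchanged by the reversal. So by reversibility, for $0\le\lambda\le1$ and $m>0$,
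$$ P^0_\om(Y_t=y,\ I_t\le m)\le(1+2d)\exp(-\lambda\phi(y)+\lambda^2m). $$
Take $\lambda=AR^{-2}$ and $m=A^{-2}R^4\log R$, where $A$ is a large constant. By Lemma \ref{balls}(a), $\bQ|B(0,kR^2)|\le CR^4e^{Ck}$. So for each $\delta>0$
$$ \bQ P^0_\om\big(d_\om(0,Y_t)>\delta R^2\log R,\ I_t\le m\big)\le C_AR^5\sum_{k\ge\delta\log R}e^{(C-A)k}, $$
where $C$ does not depend on $A$. This tends to $0$ if $A$ is large. By \eqref{It}, with probability tending to $1$ the walk at time $t$ is therefore in $B=B(0,\delta R^2\log R)$.

On the other hand $\bQ|B|\le CR^{4+C\delta}$, while $a^{-1}k_t\le CR^{2-d}$. Since $d>6$, for small $\delta$ the measure $a^{-1}k_t\mu$ gives $B$ a mass tending to $0$ in probability. Its total mass tends to $1$, by \eqref{coarse}. Hence $\Delta_t\to2$. \qed

\end{document}
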